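\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{main}{Main theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\gap}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Blow-up of 2D Euler-$\alpha$ Equations below $H^3$]{Finite Time Blow-up of 2D Euler-$\alpha$ Equations in Exterior Domain for Every Regularity below $H^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 2D Euler-$\alpha$ equations in an exterior domain are globally well-posed in $H^s$ for $s\ge3$. We prove that this range is sharp. For every $\gamma<1$ there is an initial velocity in $C^{2,\gamma}\cap H^{2+\gamma}$ whose unique solution satisfies $\|\nabla u(t)\|_{L^\infty}\simeq(T-t)^{-1}$ and leaves $H^2$ at a finite time $T$. The unfiltered vorticity is stored on a horseshoe, and the solution itself generates the flow that unmixes it.
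\end{abstract}

\maketitle

\noindent{\sl Keywords\/}: Euler-$\alpha$ equations; exterior domain; finite time blow-up; horseshoe

\noindent{\sl AMS Subject Classification} (2020): 35Q35; 35B44; 76A05

\section{Introduction}

Let $\Omega\subset\R^2$ be the exterior of a bounded, simply connected obstacle with smooth boundary $\Gamma$, and let $\alpha>0$. The Euler-$\alpha$ equations read
\begin{gather}
\partial_tv+u\cdot\nabla v+(\nabla u)^Tv+\nabla p=0,\qquad v=u-\alpha^2\Delta u,\label{ea}\\
\operatorname{div}u=0,\qquad u|_\Gamma=0,\qquad u\to0\ \text{ as }|x|\to\infty.\label{bc}
\end{gather}
They describe an inviscid fluid of second grade, and they are also the averaged model of Holm, Marsden and Ratiu \cite{HMR}. The \emph{unfiltered} vorticity $q=\curl v$ is transported by $u$, which is three derivatives smoother than $q$.

The global theory rests on this transport. We refer to \cite{KO,LNTZ,Sh2} for regular data, to \cite{BI} for $q\in L^p$, and to \cite{OS} for measures. In the exterior domain, You and Zang \cite{YZ} proved global well-posedness in $H^s$, $s\ge3$, and asked what happens for $s<3$. The question is natural, since Shkoller \cite{Sh1,Sh2} proved local well-posedness in bounded domains for all $s>2$. Global existence is sometimes quoted in that whole range (see the abstract of \cite{Sh3}), but the proof of \cite[Corollary 1]{Sh1} uses $q\in L^2$.

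We show that global existence in $H^s$ fails for \emph{every} $s\in[2,3)$, even for data in $C^{2,\gamma}$ with $\gamma$ arbitrarily close to $1$. The precise statement is the Main theorem in Section 4.

There are two main difficulties. First, $\nabla u$ scales like the circulation of $v$, which is conserved. A singularity must therefore gather an unbounded amount of circulation from fine filaments of opposite signs. For $s$ close to $3$, a region of size $r$ has to come from a filament whose width is an arbitrarily high power of $r$. Such a filament is folded many times, so the flow must be chaotic at every small scale. Second, this chaotic flow has to be generated by the vorticity that it unmixes.

We prescribe the flow only approximately. For each \emph{admissible} flow we solve a linear problem: find a vorticity which is transported by this flow, has the required regularity at $t=0$, and induces an admissible flow again. The vorticity is a sum of weak pieces, each of which is unmixed for a short time only. A fixed point argument then gives a true solution.

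The transient action of an unmixed wave goes back to Kelvin and Orr \cite{Orr}. The dominance of a strain accumulated over many scales is the principle of \cite{KS,El}. Vorticity layers constructed backward from the singular time appear in \cite{CMZ}, and two-point problems in time are used in the recent constructions of smooth Euler singularities, see \cite{Zh,SWZ}. Kakutani's theorem was applied to self-similar Euler flows in \cite{Ch}. We use none of these results.

Section 2 contains notations and preliminaries, and Section 3 the technical lemmas. The main result is stated and proved in Section 4. We end with some comments.

\section{Notations and preliminaries}

Let $V$ be the space of divergence-free fields in $H_0^1(\Omega)$. We write $J$ for the rotation by $\pi/2$, and
\[
R(\varphi)=e^{\varphi J},\quad\nabla^\perp=J\nabla,\quad M_0=\operatorname{diag}(-1,1),\quad\hat z=z/|z|,\quad\br y=\max(1,|y|).
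\]
Let $\mathcal Bv\in V$ be the solution of $u-\alpha^2\Delta u+\nabla\pi=v$. It obeys the usual Sobolev and Schauder estimates for the Stokes system.

\begin{lemma}[see \cite{YZ}]\label{known}
For $u_0\in H^5\cap V$ there is a unique global solution. It conserves $\|u\|_{L^2}^2+\alpha^2\|\nabla u\|_{L^2}^2$, and its norm in $L^\infty(0,T;H^5)$ is bounded in terms of $T$ and $\|u_0\|_{H^5}$.
\end{lemma}

If $u$ and $u+w$ are weak solutions in $L^\infty(0,T;H^2\cap V)$, then their time derivatives lie in $L^\infty(0,T;V)$, and integration by parts gives, for $\gamma>0$,
\begin{equation}\label{stab}
\begin{split}
\frac12\frac d{dt}\big(\|w\|_{L^2}^2+\alpha^2\|\nabla w\|_{L^2}^2\big)&=\int(w-\alpha^2\Delta w)\cdot(u\cdot\nabla w-w\cdot\nabla u)\\&\le C\|u\|_{H^{2+\gamma}}\|w\|_{H^1}^2 .
\end{split}
\end{equation}
In particular, the solution map is continuous from bounded sets of $H^5$, with the $H^1$ topology, into $C([0,T];H^4)$. Gradients are preserved by the operator in \eqref{ea}. Hence the solution with $u_0=\mathcal Bv_0$ is characterized by
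\begin{equation}\label{weber}
u(t)=\mathcal Bv(t),\qquad\partial_tv+u\cdot\nabla v+(\nabla u)^Tv=0,\qquad v(0)=v_0 .
\end{equation}

At small scales $\mathcal B$ is homogeneous. For a compactly supported measure $q$ of mass zero put $\G q=-\frac1{8\pi}\nabla^\perp(|z|^2\log|z|)*q$. Then $\curl(-\Delta\G q)=q$ and
\begin{equation}\label{kernel}
\nabla\G q=-\frac1{4\pi}J\big(\log|z|\,I+\hat z\otimes\hat z\big)*q .
\end{equation}

\begin{lemma}\label{dipole}
Let $q=\int(\delta_p-\delta_{p'})\,d\pi(p,p')$, where $\pi\ge0$ has mass at most one and $|p-p'|\le d$. Then
\[
|\G q(z)-\G q(z')|\le Cd\log(2+|z-z'|/d),
\]
and $|\nabla^j\G q|\le CdR^{-j}$, $j=1,2$, at distance $R\ge2d$ from the points $p$. If both marginals of $\pi$ give mass at most $(\lambda/\ell)^\kappa$ to every disc of radius $\lambda$, then
\[
\|\nabla\G q\|_{L^\infty}\le C(d/\ell)^\kappa,\qquad[\nabla\G q]_{C^\nu}\le C\ell^{-\kappa}d^{\kappa-\nu}\qquad(0<\nu<\kappa<1).
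\]
\end{lemma}

\begin{proof}
At distance $R$ from $\{p,p'\}$, one pair contributes at most $C\log(1+d/R)$ to $\nabla\G q$, and at most $C\min(R^{-1},dR^{-2})$ to $\nabla^2\G q$. Integrate along a segment for the first bound, and sum over dyadic $R$ for the last two.
\end{proof}

\begin{lemma}\label{remainder}
Let $x_0$ vary in a small neighborhood of $x_*\in\Omega$. Let $\tilde v$ be supported in a fixed disc, and suppose that $\tilde u=\G\curl\tilde v$ obeys $|\tilde u(z)|\le C\log(2+|z|)$. Then, with $z=(x-x_0)/\varrho$,
\[
\mathcal B\big[\alpha^2\varrho^{-1}\tilde v(z)\big]=\varrho\,\tilde u(z)+O(\varrho|\log\varrho|)\quad\text{in }C^{1,1/2}\text{ near }x_*,\quad\text{as }\varrho\to0 .
\]
\end{lemma}

\begin{proof}
Cut off the stream function of $\varrho\tilde u(z)$, and the corresponding pressure, in a fixed annulus in $\Omega$. The result solves the same Stokes problem up to a compactly supported force which is $O(\varrho|\log\varrho|)$ in $L^\infty$. Apply the energy estimate and the interior $W^{2,4}$ estimate.
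\end{proof}

We need two more classical facts. Every continuous function on a Jordan arc in $\mathbb C$ is a uniform limit of polynomials \cite{Wa}. Next, let $\mathcal F$ be \emph{any} map of a nonempty compact convex subset $Q$ of a Banach space into itself. Then some $v\in Q$ satisfies
\begin{equation}\label{fan}
v\in\bigcap_{\epsilon>0}\overline{\operatorname{conv}}\,\mathcal F\big(Q\cap B(v,\epsilon)\big).
\end{equation}
This is the Kakutani--Fan theorem \cite{Fan}, since the right side is nonempty and convex and has closed graph.

\section{Technical lemmas and their proofs}

We first ask which velocity gradients can be produced at the origin by vorticity that is carried by a linear flow $\dot z=M(\tau)z$. For a traceless matrix function $B(\tau)$ put $H=-JB$ and
\[
\D_MB=\tfrac12(\tr H)'-\tr(MH).
\]
Since $(\log|z|)'=\hat z\cdot M\hat z$, formula \eqref{kernel} shows that $B=\nabla\G q(0)$ must satisfy $\D_MB=0$. This constraint can be met by adding an infinitesimal rotation, because for traceless $\bar M$
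\begin{equation}\label{gauge}
\D_M\big(\psi'J+\psi[J,\bar M]\big)=\psi''-2\tr(\sym M\,\sym\bar M)\,\psi .
\end{equation}

Fix $N_0\ge1$. Let $\mathfrak M$ be the set of measurable traceless $M$ on $\R$, with $|M|\le N_0$, for which $\dot z=Mz$ has solutions $e^s,e^u$ such that
\[
\det(e^s,e^u)=1,\quad|e^s(0)|=1,\quad|e^s||e^u|\le N_0,\quad-1.1\le(\log|e^s|)'\le-0.9 .
\]
This set is weak-$*$ compact, and $e^s,e^u$ depend continuously on $M$. A \emph{configuration} is a set $\mathcal Z\subset\R\setminus\{0\}$ whose positive and negative parts are bi-infinite sequences, with gaps in $\log|Z|$ between $\gap_0$ and $L$. It is \emph{$\epsilon$-fine} if two of its points in $[1,e^{3L}]$ have gap at most $\epsilon$. A \emph{model piece} is a finite sum
\begin{equation}\label{model}
q=\sum_{Z\in\mathcal Z}g_Z'(X)\,dX\,\delta_Z,\qquad g_Z\in C_c^\infty\ \text{constant near }0,\qquad\sum_Zg_Z=0,
\end{equation}
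placed at the points $Xe^s(\tau)+Ze^u(\tau)$. Its \emph{signal} and its \emph{drift} are
\[
B[q](\tau)=\nabla\G q(\tau)(0),\qquad\mathsf D[q](Z)=\frac1Z\int_\R e^*\cdot\big(\G q(Ze^u)-\G q(0)\big)\,d\tau,
\]
where $e^*\cdot e^u=1$ and $e^*\cdot e^s=0$. Put $\Theta(Z)=\min(1,\log_+|Z|)$.

\begin{lemma}\label{control}
Given $N_0$, $L$ and $\eta\in(0,1)$, there is $\epsilon>0$ such that the following holds for all $\gap_0,\eta_1>0$. Let $M\in\mathfrak M$, let $\mathcal Z$ be $\epsilon$-fine, and let $\D_MB=0$, $|B|+|B'|\le N_0e^{-|\tau|}$. Then there is a model piece with
\begin{gather}
|B[q]-B|\le\mathcal E(\tau),\qquad\sum_k\sup_{[k,k+1]}\mathcal E\le\eta,\label{sig}\\
|\mathsf D[q](Z')-\mathsf D[q](Z)|\le C(N_0)|\Theta(Z')-\Theta(Z)|+\eta_1(1+|\log|Z||)^{-2}\label{drift}
\end{gather}
for all consecutive $Z,Z'\in\mathcal Z$. The function $\mathcal E$, the $C^2$ bounds of the $g_Z$, and a compact subset of $\{XZ\ne0\}$ containing the support of $q$ are independent of $M,\mathcal Z,B$.
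\end{lemma}

\begin{proof}
\textbf{Step 1.} Put $G(x)=\sum\sgn(Z)g_Z(Zx)$. By \eqref{kernel}, the signal depends only on $G$:
\[
-4\pi H=\int G'(x)\big(\log|z|\,I+\hat z\otimes\hat z\big)\,dx,\qquad z=xe^s+e^u .
\]
Identify $\R^2$ with $\mathbb C$ and write $z=e^s(x-\bar\zeta(\tau))$. Then $\operatorname{Im}\zeta=|e^s|^{-2}$ is strictly increasing and comparable to $|\zeta|$. So $\zeta$ describes a Jordan arc from $0$ to $\infty$. Let $F(\zeta)=\int G(x)(\zeta-x)^{-1}dx$. The matrix above has half trace $\operatorname{Re}F(\zeta)$, and its traceless part, viewed as a complex number, is $-i(e^s/|e^s|)^2\operatorname{Im}\zeta\,F'(\zeta)$.

Thus the traceless part of $B$ prescribes values $k(\zeta)$ for $F'$ on the arc. Since $\D_MB=0$ and $B(\pm\infty)=0$, we have $\operatorname{Re}\int k\,d\zeta=0$. Cut off $k$ for large $|\tau|$, and approximate $(\zeta+i)^2k$ uniformly on the arc by a polynomial in $(\zeta+i)^{-1}$. Integrating from $\infty$, we get a rational $F$ with $\operatorname{Re}F(0)=o(1)$. Subtracting a small multiple of $i/(\zeta+i)$ makes $\operatorname{Re}F(0)=0$, so that the signal vanishes at $\tau=\pm\infty$. The traceless parts now differ by $o(1)e^{-|\tau|/2}$. By the constraint, so do the traces.

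This $F$ corresponds to $G=-\operatorname{Im}F/\pi$. We modify $G$ to be compactly supported and constant near $0$, keeping $\mathrm{p.v.}\int G\,dx/x=0$. The change and its derivative $x\partial_x$ can be made $o(1)\min(|x|,|x|^{-1})^{1/2}$. Then the signal changes by $o(1)e^{-|\tau|/2}$. By compactness in $(M,B)$, finitely many $G$ suffice for a given accuracy.

\textbf{Step 2.} Let $Z_+<Z_+'$ be the close pair, and choose $Z_-\in\mathcal Z\cap[-e^L,-1]$. Let $g_0$ be an even cutoff equal to $1$ near $0$. Put the profiles $\pm\frac12G(0)g_0$ on $Z_\pm$. The remaining part $G_1$ of $G$ vanishes near $0$, and $\int G_1dx/x=0$. Hence $G_1=xg_1'$, with $g_1\in C_c^\infty$ constant near $0$. Add the profile $g_1(X/Z_+)/\log(Z_+'/Z_+)$ on $Z_+'$ and its negative on $Z_+$. Their contribution to $G$ is a difference quotient which tends to $xg_1'$ as $\epsilon\to0$. For small $\epsilon$ we obtain a piece $q_1$ satisfying \eqref{sig} with $\eta/2$.

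\textbf{Step 3.} We correct the drift. A model piece consists of dipoles along $e^s$, and also of dipoles along $e^u$. Apply Lemma \ref{dipole} to the first description for $\tau>0$ and to the second for $\tau<0$. This gives
\begin{equation}\label{tails}
|\mathsf D[q](Z)-\mu(1-\Theta(Z))|\le C\min(|Z|,|Z|^{-1})^{1/2},\qquad\mu=\int e^*\cdot B[q]e^u\,d\tau .
\end{equation}
For $q_1$ we have $|\mu|\le C(N_0)$. Let $h$ equal $Z\big(\mu(1-\Theta)-\mathsf D[q_1]\big)$ at the points of $\mathcal Z$ with $|\log|Z||\le N_1$, vanish at the other points, and be affine in between. Then $h''=\sum p_Z\delta_Z$, with $\sum p_Z=0$ on each half-line.

Let $q^\lambda$ have the profiles $p_Zg_0(e^{-\lambda}X)$. The $Z$-component of its velocity has the Fourier transform
\[
-k_1^2k_2^2\,|k|_\tau^{-4}\,e^\lambda\hat g_0(e^\lambda k_1)\hat h(k_2),
\]
where $|k|_\tau$ is the Euclidean length of the covector $k_1dX+k_2dZ$. Since $\int e^\lambda\hat g_0(e^\lambda k_1)d\lambda=\pi/|k_1|$, the integral of this component over $\lambda\in\R$ equals, on $X=0$,
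\[
-c(\tau)h(Z),\qquad c(\tau)=\frac12\int\frac{|x|\,dx}{|(x,1)|_\tau^4}\simeq1 .
\]
Up to a dilation, $q^\lambda$ is a piece of fixed size at the time when $|e^s|^2=e^{-\lambda}$. Its contribution decays exponentially away from that time, and \eqref{tails} holds uniformly in $\lambda$.

Let $\chi\ge0$ be a smooth bump of integral one, and $q_2=N^{-1}\int\chi(\lambda/N)q^\lambda d\lambda$. Exchanging the integrals in $\lambda$ and $\tau$, we get
\[
\mathsf D[q_2](Z)=-\bar c\,h(Z)/Z+O(1/N),\qquad\bar c\simeq1,
\]
locally uniformly in $Z\ne0$. With \eqref{tails}, this proves \eqref{drift} for $q=q_1-q_2/\bar c$, if $N_1$ and then $N$ are large.

The function $G$ of $q_2$ is even. Since $\sum p_Z=0$ on each half-line, $|xG'|\le CN^{-2}$, and $G'$ is supported in $|\log|x||\le CN$. Pairing $x$ with $-x$, we see that $B[q_2]$ is $O(N^{-2})$ for $|\tau|\le CN$ and decays exponentially beyond. So \eqref{sig} holds for large $N$.
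\end{proof}

We next describe the reference flow. Let $m$ be a large even integer. Take $W\in C_c^\infty(-2,2)$ with $W(x)=10\sin mx$ for $|x|\le3/2$ and $|W'|\le Cm$, and put
\[
\Phi(X,Z)=\big(e^{-3}(X-W(x)),\ e^{-1}(Z+W(x))\big),\qquad x=X+Z .
\]
The new value of $x$ is $e^{-1}x+(e^{-1}-e^{-3})(W(x)-X)$. In the \emph{box} $\{|x|\le1,\ |X|\le1/3\}$ choose $m/2$ of the strips $\{|\sin mx|\le1/2\}$, including two \emph{entry strips} on which $\pm x\in[0.8,0.9]$. The image of each strip crosses $|x|\le1.1$ and lies in $|X|\le0.3$. On the strips, $D\Phi$ maps the cone $|\delta X|\le|\delta x|/3$ strictly into itself and expands it by at least $2m$, while $\det D\Phi=e^{-4}$.

So $\Phi$ has a horseshoe, and the following holds for every sequence of maps $C^1$-close to $\Phi$ \cite[\S6.2]{KH}. Each sequence of strips is the itinerary of a stable curve which crosses the box. These curves are contracted by a factor at most $1/m$ per step. The maps and their inverses have Lipschitz constants at most $C_\flat m$, with $C_\flat$ absolute. The strips are at least $1/m$ apart.

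We realize $\Phi$ by a weak kick followed by a strong shear. Put $W_0=2W/(1-e^{-1})$. For $g_*\in C_c^\infty(\R)$, let $w^0$ be the field $\G\big(g_*'(y_1)\delta(y_2)\big)$ minus its value at $0$. By \eqref{kernel}, $\partial_1w^0_2(\cdot,0)$ is $-1/4$ times the Hilbert transform of $g_*$. Given $\delta_1>0$, we may thus choose $g_*$ so that
\[
|\partial_1w_2^0(\cdot,0)-W_0'|\le\delta_1/2 .
\]
Let $w(s,y)$ be $1$-periodic in $s$, equal to $e^{-3s}w^0(e^{3s}y)$ in the \emph{kick phase} $0\le s\le1/2$, and zero for $1/2<s<1$.

Let $\vartheta\ge0$ be smooth and $1$-periodic, vanishing exactly in the kick phases. Let $\cc$ be the periodic solution of $\cc'+2\cc=\vartheta$, and normalize $\vartheta$ so that $\cc(0)=1$. For large $Y$ and $0\le\theta\le1$ put $N_\theta=M_0+\theta Y\vartheta\,e_1\otimes e_2$. Let $\psi_\theta$ be the periodic solution of $\psi''-2|\sym N_\theta|^2\psi=-\D_{N_\theta}\partial_\theta N_\theta$, and set $\omega_\theta=\int_0^\theta\psi_{\theta'}d\theta'$ and
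\[
M_\theta=R(\omega_\theta)N_\theta R(-\omega_\theta)+\omega_\theta'J,\qquad P_\theta(s)(X,Z)=R(\omega_\theta)(X+\theta\cc Z,\ Z/Y).
\]
The change of variables $P_\theta$ conjugates the flow of $M_0$ to that of $M_\theta$. By \eqref{gauge},
\begin{equation}\label{horizontal}
\D_{M_\theta}\partial_\theta M_\theta=0 .
\end{equation}

From now on $s\le0$ denotes a similarity time. For small $\beta,\varrho>0$ and a fluid trajectory $x_0(t)$ with $x_0(0)=x_*$, we put
\begin{equation}\label{scaling}
\begin{gathered}
T=1/\beta,\qquad T-t=e^{\beta s}/\beta,\qquad z=(x-x_0(t))/\varrho=e^{2s}y,\\
U(s,y)=-\varrho^{-1}e^{(\beta-2)s}\big(u(t,x)-u(t,x_0(t))\big).
\end{gathered}
\end{equation}
Trajectories obey $dy/ds=U-2y$. The initial time is $s=0$ and the singular time is $s=-\infty$. The words ``forward'' and ``backward'' always refer to $s$. The \emph{field} of a measure $q$ in the variable $z$ is $e^{(\beta-2)s}(\G q(z)-\G q(0))$. The reference gradient is
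\[
\M(s,\rho)=a(\rho)M_{\theta(\rho)}(s),\qquad\rho=\tfrac12\log\br y,
\]
where $a=\min(1,e^{2-\beta\rho})$ and $\theta=\min(1,(2-\beta\rho)_+)$. Along a trajectory, $\tau=\int a\,ds$ is called the \emph{clock}. For a large integer $n_*$ put $r_*=e^{2n_*}/\beta$.

The parameters are chosen in the order
\begin{equation}\label{order}
m;\quad\delta_1,C_1,\ell_0;\quad Y,C_2,\Lambda,L;\quad\delta;\quad\eta,j_1,\eta_1,C_3;\quad\kappa,\nu,j_2,C_4;\quad\beta;\quad n_*;\quad\varepsilon_0;\quad\varrho .
\end{equation}
The constants $K,C_*,c_0$ are absolute, and $C_Y$ denotes constants depending only on the parameters up to $Y$. No constant depends on the flow or on the time interval unless we say so. Let $\chi_0(s)\in[0,1]$ be continuous and periodic, equal to $1$ within distance $\ell_0$ of $\frac12\mathbb Z$ and to $0$ beyond $2\ell_0$. We require $C_1\ell_0\le\delta_1$. Let $[f]_y$ be $\br y^\nu$ times the $C^\nu$ seminorm of $f$ on $B(y,\br y/2)$.

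Consider fields $U=U^I+U^{II}$ on $\{\sigma\le s\le0,\ |z|\le5r_*\}$. Both parts are divergence-free, vanish at $y=0$, and are continuous in $s$ with values in $C^{1,\nu}$. Let $M(s,\rho)$ be the mean of $\nabla U^{II}$ over $|y|\le e^{2\rho}$. Let $\varphi(s,\rho)$ be a Lipschitz angle, independent of $\rho$ for $\rho\le2/\beta$, with $\varphi(0,\cdot)=0$. We impose (A0) for $r_*\le|z|\le5r_*$, and (A1)--(A3) for $|z|\le r_*$.
\begin{itemize}
\item[(A0)] $|\nabla U|\le C_*a$.
\item[(A1)] With $R_s=R(\varphi(s,0)+\omega_1(s))$,
\begin{gather*}
\big|\nabla\big(YR_s^{-1}U^I(s,R_sy)-w(s,y)\big)\big|\le\delta_1+C_1\chi_0(s),\\
|\nabla U^I|+[\nabla U^I]_y\le C_2\br y^{-c_0}+\beta^2a .
\end{gather*}
\item[(A2)] $|\nabla U^{II}-M|+[\nabla U^{II}]_y\le C_4\beta a$, and for $|y'|\le2\br y$
\[
|U^{II}(y')-U^{II}(y)-M(y'-y)|\le C_3\beta a\,|y'-y|\log\frac{9\br y}{|y'-y|}.
\]
\item[(A3)] Put $E=\big(R(-\varphi)MR(\varphi)-\M\big)/a$. For $\rho\le2/\beta$ we have $|E|\le\delta\Lambda e^{\Lambda\theta}$. For $\rho\ge2/\beta$,
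\[
|\sym E|\le\delta,\quad|E|\le K\delta,\quad|(\partial_s-\partial_\rho)\varphi|\le K\delta a,\quad|\partial_\rho\varphi|\le K\delta\beta .
\]
\end{itemize}

The last condition requires some geometry. Mollify $\varphi$ and $\theta$ over unit lengths in $\rho$ and in the clock, keeping $\varphi=0$ at $s=0$. With the mollified functions, define $\xi=(X,Z)$ by $y=R(\varphi)P_\theta\xi$. Outside the kick phases all points are called \emph{free}. In a kick phase, with $s$ taken mod $1$ and $\tilde y=(X+\cc Z,Z/Y)$, a point is free if
\[
|\tilde y_1|\ge2e^{-3s}\ \text{ and }\ |\tilde y_2|\le h_0,\qquad\text{or}\qquad|\tilde y|\ge R_0 .
\]
Here $R_0$ and $h_0$ depend only on $g_*$ and $\delta_1$, and are chosen so that $|\partial_1w_2|\le\delta_1$ and $|w_2|\le\delta_1|\tilde y|$ at free points. By (A1)--(A3),
\begin{equation}\label{hyp}
\dot\xi=(aM_0-2)\xi+e(s,\xi),\qquad|\nabla e|+|e|/|\xi|\le Ca(\delta_1+C_1\chi_0)\ \text{ at free points},
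\end{equation}
with $C$ absolute. Indeed, $U^{II}$ and the variation of the frames contribute errors which vanish with $\delta$ and $\beta$. The field $w/Y$ becomes $w_2(s,\tilde y)(-\cc,1)+O(1/Y)$.

Integrating this last field over a kick phase, we also see that the maps from time $k$ to time $k+1$ are $C^1$-close to $\Phi$ on $|\xi|\le10$, if $\delta_1$ is small and $Y$ is large. For $s>0$ we continue the dynamics by $\Phi$.

We call a length \emph{unscaled} if it is measured in $e^{2s}\xi$. The cone argument applied to \eqref{hyp} gives the following, both for the position vector of a free trajectory and for a secant made of free points. A \emph{vertical} vector, $|\Delta X|\le10|\Delta Z|$, is drawn forward into the cone of aperture $C\delta_1$. Its unscaled length is multiplied by a factor between $C^{-1}e^{0.99\tau}$ and $Ce^{1.01\tau}$, and no vector grows faster. The same holds backward for \emph{horizontal} vectors, $|\Delta Z|\le10|\Delta X|$. In particular, a trajectory near the $Z$-axis stays free until it approaches the box, and this takes a clock time at most $7/\beta$.

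A \emph{label} $(\pm,k,\iota)$ consists of an entry strip, an integer entry time $k$, and a sequence $\iota$ of strips. Its \emph{marked leaf} is the corresponding stable curve at time $k$, carried by the flow. Before time $k$ we use only the part which reaches the box through free points. It is a horizontal graph which crosses $X=0$. The \emph{unstable leaves} are the images of the segments $X=\mathrm{const}$ at time $\sigma$. Sequences $\iota$ carry the uniform product measure.

Fix two sequences $\iota^0,\iota^1$ which first differ at the place $j_1$. The leaves with labels $(\pm,k,\iota^0)$ and $(\pm,k,\iota^1)$ are called \emph{tracks}. The \emph{gap} $\gap$ of two consecutive tracks is the difference of their values of $\log|Z|$ on $X=0$.
\begin{itemize}
\item[(A4)] For $\rho\ge\beta^{-1/2}$ and $|z|\le r_*/2$, all gaps obey $\gap\le L$ and $1/\gap\le L(C_\flat m)^{j_1}$. If the two tracks have the same $k$, then $\gap\le Lm^{-j_1}$.
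\end{itemize}
We say that $U$ is \emph{$\lambda$-admissible} on $[\sigma,0]$ if, for some decomposition and some $\varphi$, (A0)--(A4) hold with the right sides multiplied by $\lambda$. It is \emph{admissible} if this holds for some $\lambda<1$.

\begin{lemma}\label{geometry}
Assume (A1)--(A3).

(i) Let two unstable leaves, with free backward orbits, cross a square of side $\ell$ at distance $\simeq\ell$ from the $Z$-axis. If their horizontal distance is $\lambda\ell$ at one height, then it is at most $C\lambda^{0.9}\ell$ at all heights.

(ii) Let two marked points in the vertical cone have relative distance $\lambda=|y-y'|/|y|$, and relative distance $\lambda'$ at their common entry time. Then $\lambda'\le C\lambda^{2\kappa}$. If their secant is vertical, then also $\lambda\le C\lambda'^{2\kappa}$. Here $C$ and $\kappa\in(0,1/4)$ depend only on $C_Y$ and $C_3$.

(iii) Between $\rho=\beta^{-1/2}$ and the entry, a gap changes by a factor at most $C_Y$.
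\end{lemma}

\begin{proof}
(i) Go backward for the clock time $\tau=\frac12\log(1/\lambda)$. The length of the leaves and their distance are then both at most $C\lambda e^{1.01\tau}\ell$, so the same is true of their distance at all heights. Coming back gains the factor $Ce^{-0.99\tau}$. If the time $\sigma$ is reached earlier, the leaves are parallel there and the same bound holds.

(ii) By (A3), the system $\dot y=(M-2)y$ along the first trajectory is diagonal in a frame of condition number $C_Y$. Both $y$ and $y-y'$ solve it with a relative error at most
\[
C_Y\big(C_3\beta a\log(9/\lambda)+\br y^{-c_0}\big).
\]
Compare the unstable component of $y$ with the norm of $y-y'$ in this frame. We find that $\log(1/\lambda)$ decreases at most at this rate. For a vertical secant we use its unstable component, and the increase is bounded in the same way. Since $\int\beta a\,ds\le7$ and $\int\br y^{-c_0}ds\le C_Y$, Gr\"onwall's inequality gives (ii).

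(iii) Argue as in (ii) with the error $C_Y(C_4\beta+\br y^{-c_0})$. The time involved is $O(\beta^{-1/2})$, so the first term is negligible.
\end{proof}

Points of the box at distance $\lambda'$ share $\log(1/\lambda')/\log(C_\flat m)-C$ further symbols, and each symbol has probability $2/m$. So (ii) yields the following, before and after the entry. For a given sign and entry time,
\begin{equation}\label{frost}
\text{the leaves meeting a disc }B(y,\lambda\br y)\text{ have measure at most }C\lambda^\kappa .
\end{equation}

A \emph{rectangle} is a measure $\delta_{p_{11}}-\delta_{p_{12}}-\delta_{p_{21}}+\delta_{p_{22}}$, where $p_{ij}$ is the intersection of the $i$-th of two marked leaves with the $j$-th of two unstable leaves. A \emph{piece} of radius $r$ and strength $S$ is $S$ times a superposition of rectangles of bounded total weight, whose corners have $|z|\simeq r$ at a given \emph{launch time}. It is transported by the flow in both directions. We pair the corners along marked leaves after the launch, and along unstable leaves before it. Put $\br z_s=\max(|z|,e^{2s})$. If $\tau\ge0$ is the clock time between the launch and $s$, the cone estimates and the contraction in the box give
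\begin{equation}\label{pair}
|p-p'|\le Cre^{-0.9\tau},\qquad r/C\le\br p_s\le Cre^{2\tau}.
\end{equation}

\begin{lemma}\label{decay}
Suppose that at time $s$ all corners have $\tau\ge\tau_0$, and that their distribution gives mass at most $C(\lambda/r)^\kappa$ to discs of radius $\lambda$. Let $\nu\le\kappa/10$ and $c=\kappa/20$. Then
\[
\big|\nabla\G q(z)-\mathbf 1_{\br z_s\le r}\nabla\G q(0)\big|+[\nabla\G q]_y\le CSe^{-c\tau_0}\min\Big(\frac{\br z_s}r,\frac r{\br z_s}\Big)^c,
\]
and $|\nabla\G q(0)|\le CSe^{-c\tau_0}$.
\end{lemma}

\begin{proof}
Split the pairs according to the dyadic size $R'\ge r/C$ of $\br p_s$. By \eqref{pair}, their length is at most $d=Cre^{-0.4\tau_0}(r/R')^{1/4}$. Put $R=\br z_s$ and apply Lemma \ref{dipole}. The part with $R'\simeq R$ contributes at most $CS(R/r)^\nu(d/r)^{\kappa-\nu}$. A part with $R'\ll R$ contributes at most $CSd/R$. A part with $R'\gg R$ has gradient at most $CSd/R'$, which varies by at most $CSdR/R'^2$ on the disc of radius $2R$. Now sum over $R'$.
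\end{proof}

The next lemma produces the kick by vorticity which is far from the box in the variable $\xi$.

\begin{lemma}\label{kick}
Let $U$ be admissible on $[\sigma,0]$. For each integer $k\in[\sigma-\frac12,-1]$ there is a piece of radius $e^{2k}$ and strength $e^{-\beta k}/Y$, with uniformly distributed sequences $\iota$. It satisfies the hypothesis of Lemma \ref{decay} with exponent $0.45$ and constants $C_Y$. The sum of the fields of these pieces obeys (A1) with the right sides divided by $4$.
\end{lemma}

\begin{proof}
We measure unscaled lengths in units of $e^{2k}$, and we remove the rotation $R_s$. Put $k'=k+\lfloor\frac12\log Y\rfloor$. At time $k+\frac12$ the leaves with entry time $k'$ have $Y^{0.49}\le|Z|\le Y^{0.51}$. Those which meet a $\xi$-disc of radius $\lambda$ have measure at most $C(\lambda Y^{-0.49})^{1/2}$.

At this time we put on each leaf $(+,k',\iota)$ the measure which has the same $y_1$-distribution as the vorticity of $w(\frac12,\cdot)$, and we average over $\iota$. This is the \emph{base}. At time $\max(k,\sigma)$ we slide the base along the unstable leaves onto the leaves $(-,k',\iota')$, average over $\iota'$, and change the sign. This is the \emph{partner}. Together they form a piece.

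The base lies near the line $X=-\cc Z$ and the partner lies in $\{X<0,Z<0\}$. The quantity $e^{2s}\cc(s)$ is constant in each kick phase, and is multiplied by $e^2$ from one phase to the next. Hence all these points are free, except for the base in its own kick phase.

In that phase the flow in $y$ is $C^1$-close to the linear one, and the base lies in $|y_2|\le CY^{-0.49}$. So the base converges weakly to the vorticity of $w$ as $Y\to\infty$, and its $y_1$-marginal has bounded density. By Lemma \ref{dipole}, $Y$ times the gradient of its field converges uniformly to $\nabla w$. Outside the kick phases, secants obey
\begin{equation}\label{secant}
\begin{split}
\Delta\dot y_1&=-3\Delta y_1+\vartheta\,\Delta Z+o(1)|\Delta\xi|,\\
\Delta\dot Z&=-\Delta Z+O(\delta_1+C_1\chi_0)\Delta y_1+o(1)|\Delta\xi| .
\end{split}
\end{equation}
If $\ell_0$ is small, $y_1$ is distorted by at most a factor $2$ on each leaf within time $\ell_0$ of the phase. The gradient then stays below $C(g_*)/Y$, and we fix $C_1$ as a large multiple of $C(g_*)$.

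We claim that the partner at all times, and the base at all other times, give mass at most $C(\lambda Y^{-0.4})^{0.45}$ to Euclidean discs of radius $\lambda$, until the entry. Here $C$ is independent of $Y$. It suffices to foliate each measure by curves along which this bound holds at the launch, and whose secants keep a Euclidean length at least $c$ times their initial $\xi$-length.
\begin{itemize}
\item For the base, fix $y_1$ and vary $\iota$. By \eqref{secant}, $|\Delta y_1|\ge c|\Delta Z|\int\vartheta$ in the two adjacent shear phases. Beyond them the secants stay away from the direction $(-\cc,1)$ and expand.
\item For the partner in forward time, fix the unstable leaf and vary $\iota'$. The secants lie in the narrow vertical cone.
\item For the partner in backward time, fix $y_1,\iota'$ and vary $\iota$. The secants lie in the narrow horizontal cone. Lemma \ref{geometry}(i), with $\ell=Y^{0.51}$, gives the initial bound.
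\end{itemize}

By Lemma \ref{geometry}(i) again, pairs on a marked leaf have initial length at most $CY^{0.1}$. So the forward dipoles have length at most $CY^{0.1}e^{-0.9\tau}$. Backward we may use either pairing, and get the length
\[
C\min\big(Y^{0.1}e^{1.1\tau},\,Y^{0.51}e^{-0.9\tau}\big)\le CY^{0.35}e^{-\tau/10}.
\]
After the entry, discs have mass at most $C\lambda^{1/2}$, and the dipoles have length at most $CY^{-0.3}e^{-\tau/10}$. In all cases Lemma \ref{dipole} bounds the gradient of the field by $CY^{-1-c}e^{\beta(s-k)}e^{-c\tau}$.

We have $\tau\ge s-k-C$ for $s\ge k$, and $\tau\ge\min(k-s,1/\beta)-C$ for $s\le k$. So the sum over $k$ is $O(Y^{-1-c})$, which proves the first inequality in (A1). For the second, sum Lemma \ref{decay} over $k$. The terms with $k-s\le1/\beta$ give $C_Y\br y^{-c_0}$, and the others give $C_Y\beta^{-1}e^{-c/\beta}a$.
\end{proof}

\section{Blow-up theorem for Euler-$\alpha$ equations in 2D exterior domain}

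Fix $\gamma\in(0,1)$ and $x_*\in\Omega$. To a field $\tilde v_0\in C^3$ supported in $|z|\le4r_*$ we associate the global solution with
\begin{equation}\label{datum}
u_0=-\mathcal B\big[\alpha^2\varrho^{-1}\tilde v_0((x-x_*)/\varrho)\big],
\end{equation}
and the field $U$ given by \eqref{scaling}. We first construct regular solutions which follow the scenario for an arbitrarily long similarity time.

\begin{prop}\label{finite}
One can choose the parameters \eqref{order} and a constant $C_5$ with the following property. For every $s_1<0$ there is such a $\tilde v_0$, with $\|\tilde v_0\|_{C^\gamma}\le C_5$, for which $U$ is admissible on $[s_1,0]$.
\end{prop}

\begin{proof}
In Steps 1--4, $U$ is any solution which is admissible on some $[\sigma,0]\subset[s_1,0]$. We build a vorticity transported by $U$ and estimate its field $U^\sharp$, which we call the \emph{response}. We write $o(1)$ for quantities that are uniformly small when $j_2$ is large and then $\beta$ is small.

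\textbf{Step 1.} \emph{Construction of the response.} The part $U^{\sharp I}$ is given by Lemma \ref{kick}. The part $U^{\sharp II}$ comes from a top piece and from layers.

Let $w_*$ be divergence-free, equal to $M_0z$ for $|z|\le3r_*$, and cut off smoothly inside $|z|\le4r_*$. Put $A_*=e^{2-\beta n_*}$. The top piece is the vorticity of $-A_*\Delta w_*$ at $s=0$. As $n_*\to\infty$ we have $A_*T\to0$, so the flow on $r_*/4\le|z|\le5r_*$ tends to the identity in $C^1$, after scaling by $r_*$. Hence this piece generates $A_*w_*$ up to a relative error at most $\beta^2$. For the same reason the other pieces stay in $|z|\le r_*/2$.

For an integer $n<n_*$ put
\[
\rho_n=(n-s)_+,\quad a_n=a(\rho_n),\quad\varphi_n=\varphi(s,\rho_n),\quad M_n=M(s,\rho_n)/a_n .
\]
We regard these as functions of the layer clock $\tau_n=\int a_nds$. We continue $M_n$ beyond $[\sigma,0]$ by the reference matrices, with $\varphi$ and $\theta$ frozen. By (A3), $M_n\in\mathfrak M$ with $N_0=C_Y$. The target $B_n$ of layer $n$ is defined by
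\[
\beta a_nB_n=R(\varphi_n)\big[\M(s,\rho_n)-\M(s,\rho_{n+1})\big]R(-\varphi_n).
\]
It vanishes outside $I_n=[\sigma,0]\cap\{n+1-s\ge1/\beta\}$, an interval of clock length at most $2/\beta+1$. By (A3) and \eqref{horizontal},
\begin{equation}\label{defect}
|\D_{M_n}B_n|\le\begin{cases}C\delta,&\rho_n\ge2/\beta,\\ C_Y(\delta\Lambda e^{\Lambda\theta}+\beta),&1/\beta\le\rho_n\le2/\beta-1,\end{cases}
\end{equation}
with $C$ absolute. On the two remaining unit intervals the bound is $C_Y$.

Put $\bar M_n=R(\varphi_n)M_{\theta(\rho_n)}R(-\varphi_n)$ and $\mathcal R\psi=\psi'J+\psi[J,\bar M_n]$. In \eqref{gauge} we have $2\tr(\sym M_n\sym\bar M_n)\ge3$. So there is $\psi_n$, vanishing at both ends of $I_n$, such that $B_n+\mathcal R\psi_n$ satisfies the constraint on $I_n$.

Extend this sum to a Lipschitz solution of the constraint which vanishes at clock distance $2$ from $I_n$. To do so, extend the traceless part, obtain the trace by integration, and add a bump times $\sym\bar M_n$ to $H$ so that the trace returns to zero. Now split the extension by a partition of unity of unit length, and restore the constraint for each term by a decaying correction $\mathcal R\psi$ on $\R$. By uniqueness these corrections sum to zero. We have written the extension as a sum of targets as in Lemma \ref{control}, centered at launch times in $I_n$.

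At each launch time the tracks near $|z|=e^{2n}$, scaled by $e^{-2n}$, form part of a configuration. It is $\epsilon$-fine by (A4) if $j_1$ is large. Take the model piece \eqref{model} from Lemma \ref{control}. Replace each line $X=\mathrm{const}$ by the unstable leaf through $e^{2n}Xe^s$. Replace each $\delta_Z$ by the average over the marked leaves whose labels agree with that of the track up to the place $j_2$. We obtain a piece of radius $e^{2n}$, to which we give the strength $\beta a_ne^{-\beta s}$, evaluated at the launch.

On bounded clock intervals and bounded ranges of scales, (A2) shows that the flow is $C^1$-close to the linear flow of $M_n$. By the cone estimates the leaves are close to lines parallel to $e^s$ and $e^u$. By Lemma \ref{geometry}(ii) the averaged leaves are close to their track. So on such ranges the piece converges weakly to its model.

\textbf{Step 2.} \emph{Conditions (A0) and (A2).} Lemma \ref{decay} applies to these pieces. After the launch its hypothesis follows from \eqref{frost}. Before the launch it holds with exponent $0.9$ and a constant independent of $C_3,j_2,C_4$. This follows from Lemma \ref{geometry}(i), because marked leaves expand backward.

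Let $\Delta$ be the lag from the launch, measured by $\tau_n$. On $I_n$ the corners have $\rho\le\rho_n+1.1/\beta$, and afterwards $\rho\le2.2/\beta$. Hence $\tau_0\ge\Delta/4$. The factor $a_ne^{-\beta s}$ changes by at most $e^{\beta\Delta}$, and $\beta\ll\kappa$. Summing over all launch times and layers gives (A0) and the first inequality of (A2), with constants independent of $\beta$ and of the assumed $C_4$. We choose $C_*$ and $C_4$ so that they hold with the factor $1/4$.

The constant $C_3$ must not depend on $\kappa$. Pieces before their launch cause no problem. Pieces with lag larger than some $\Delta_0(\kappa,j_2)$ contribute at most $\beta a$ in total. Split each remaining piece according to its tracks, and consider the part on a track of current radius $R'$.

This part consists of dipoles of length $d\le CR'e^{-1.8\tau}$. Moreover $\|\nabla\G q\|_{L^\infty}\le CS$, with $C$ depending only on the profiles. Indeed, this is true for a smooth density of mean zero on a straight segment of any length. For bounded lag the leaves converge to straight segments, and the gradients converge uniformly by Lemmas \ref{geometry}(i) and \ref{dipole}. So the increment of $\G q$ over a distance $\lambda R'$ is at most
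\[
CS\lambda R'\min\big(1,(e^{-1.8\tau}/\lambda)^{1/2}\big).
\]
A track receives a bounded number of pieces per unit clock time. By (A4), each dyadic annulus contains a bounded number of tracks. Summation over $\tau$ gives the factor $\log(9/\lambda)$. Tracks at other scales give a convergent geometric series, by the first part of Lemma \ref{dipole}. This proves the second inequality of (A2) with the factor $1/4$, for a $C_3$ depending only on the earlier parameters.

\textbf{Step 3.} \emph{The linear part.} By \eqref{sig} and Lemma \ref{decay},
\begin{equation}\label{linear}
M^\sharp(s,\rho)=e^{\beta s}A_*M_0+\sum_{\rho_n\ge\rho,\ s\in I_n}\beta a_n(B_n+\mathcal R\psi_n)+O\big((\eta+o(1))a\big).
\end{equation}
Let $\psi_n^0$ be the part of $\psi_n$ generated by the first line of \eqref{defect}. For $\rho_n\ge2/\beta$ we have $|\psi_n^0|+|\psi_n^{0\prime}|\le C_0\delta$, with $C_0$ absolute. There $\psi_n-\psi_n^0$ decays exponentially with the clock distance from $\rho_n=2/\beta$, so it contributes $O(C_Y\beta a)$ to \eqref{linear}. For $\rho\ge2/\beta$ define
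\[
\varphi^\sharp(s,\rho)=\int_\rho^\infty\beta e^{-\beta(\rho'-\rho)}(\varphi_n+\psi_n^0)(s)\,d\rho',\qquad n=\lceil\rho'+s\rceil,
\]
where the integrand is zero for $n\ge n_*$. Then $\varphi^\sharp(0,\cdot)=0$. Since $a(\rho')=a(\rho)e^{-\beta(\rho'-\rho)}$,
\begin{equation}\label{angle}
|(\partial_s-\partial_\rho)\varphi^\sharp|\le\tfrac12(K+C_0)\delta a,\qquad|\partial_\rho\varphi^\sharp|\le\beta\big(|\varphi^\sharp-\varphi|+(C_0+1)\delta\big).
\end{equation}
The angles in \eqref{linear} differ from $\varphi(s,\rho)$ by at most $K\delta\beta(\rho_n-\rho)$. A Taylor expansion therefore gives
\begin{equation}\label{far}
M^\sharp/a=R(\varphi^\sharp)M_0R(-\varphi^\sharp)+\omega J+O(K^2\delta^2+\eta+o(1)),\qquad|\omega|\le C_0\delta .
\end{equation}
We fix $K=4C_0+8$.

For $\rho\le2/\beta$ the remaining targets telescope. Suppose that
\begin{equation}\label{close}
|\varphi^\sharp-\varphi|\le2\delta .
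\end{equation}
Then \eqref{defect} bounds the error with respect to the angle $\varphi^\sharp(s,2/\beta)$ by
\begin{equation}\label{near}
|E^\sharp|\le C_Y\delta\Big(K+\int_0^\theta\Lambda e^{\Lambda\theta'}d\theta'\Big)\le\tfrac14\delta\Lambda e^{\Lambda\theta},
\end{equation}
if $\Lambda$ is large. At $s=0$ the hypothesis \eqref{close} is trivially true.

\textbf{Step 4.} \emph{Size of the initial datum.} In this step $C$ may depend on all parameters up to $n_*$, while $C_\sharp$ denotes absolute constants. Consider a piece whose latest entry time is $k$, and put $n=\max(0,-k)$. Its radius is $r\simeq e^{-2n}$ and its strength is at most $Ce^{\beta n}$. At most $C$ pieces have a given $n$.

At $s=0$ the piece consists of dipoles of length at most $Cm^{-n}$. Each dipole is the curl of a vector measure of unit density on its segment. Mollify the superposition of these vector measures at the scale $\varepsilon_n=\varepsilon_0(eC_\flat m)^{-n}$, and call the result $v_P$.

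Segments that meet a given disc of radius $\varepsilon_n$ have endpoints within $Cm^{-n}$ of each other. So their labels share $j$ symbols before time $0$ and $j$ symbols after it, where $j\le n$ and $(C_\flat m)^{-j}\le Cm^{-n}$. These labels have measure at most $C(m/2)^{-2j}\le CC_\sharp^nm^{-2n}$. It follows that
\[
\|v_P\|_{L^\infty}+\varepsilon_n\|\nabla v_P\|_{L^\infty}\le CC_\sharp^nm^{-2n}\varepsilon_n^{-1},
\]
and therefore
\begin{equation}\label{gain}
\|v_P\|_{C^\gamma}\le C(\varepsilon_0)\big(C_\sharp m^{\gamma-1}\big)^n .
\end{equation}
We choose $m$, the first of our parameters, so that $C_\sharp m^{\gamma-1}\le1/2$. Then
\[
\tilde v_0^\sharp=-A_*\Delta w_*+\sum_Pv_P\qquad\text{obeys}\qquad\|\tilde v_0^\sharp\|_{C^\gamma}\le C_5,
\]
with $C_5$ independent of $s_1$. The sum is finite, so also $\|\tilde v_0^\sharp\|_{C^{3,1}}\le C_6(s_1)$.

We check that the mollification is harmless. At every time in $[\sigma,0]$ it moves a corner by at most $\varsigma r$, where $\varsigma=C\varepsilon_0e^{-n}$. Indeed, the backward orbit spends $n+O(1)$ steps in the box and a bounded clock time outside it. By incompressibility, the mollified corners give mass at most
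\[
C\min\big(\lambda^2/\varepsilon_n^2,\ (\lambda/r+\varsigma)^\kappa\big)\le C(\lambda/r)^{\kappa'},\qquad\kappa'=\kappa/(C_\sharp\log m),
\]
to discs of radius $\lambda$. Fix $\nu=\kappa'/10$. By Lemma \ref{dipole}, $\nabla\G q$ changes in $C^\nu$ by at most $Ce^{\beta n}r^{-\nu}\varsigma^{\kappa'-\nu}$. The sum over all pieces tends to zero with $\varepsilon_0$.

Finally we pass from $\G$ to $\mathcal B$. The dipoles of a piece have length at most $Cr$, and $\sum_ne^{\beta n}e^{-2n}(1+n)<\infty$. So the hypothesis of Lemma \ref{remainder} holds uniformly. If the datum of $U$ is bounded by $C_5$, then $\|u\|_{H^1}\le C\varrho^{1/2}$, by conservation of energy and the embedding $L^{4/3}\subset H^{-1}$. The mean of $u$ over $|z|\le r_*$ is then $O(\varrho^{1/4})$. By admissibility so is $u(t,x_0(t))$, and $x_0(t)$ stays near $x_*$.

We absorb both errors in $U^{\sharp II}$ by taking $\varepsilon_0$ and then $\varrho$ small. From now on $U^\sharp$ is the field obtained by transporting $\tilde v_0^\sharp$ with $U$ and applying $\mathcal B$. It satisfies (A0)--(A2) with the factor $1/2$, and it is $\frac12$-admissible at $s=0$.

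\textbf{Step 5.} \emph{The fixed point.} Let $Q$ be the set of $\tilde v_0$ supported in $|z|\le4r_*$, with
\[
\|\tilde v_0\|_{C^\gamma}\le C_5,\qquad\|\tilde v_0\|_{C^{3,1}}\le C_6(s_1),
\]
for which $U$ is $\frac12$-admissible at $s=0$. At $s=0$ we have $\varphi=0$, and the tracks are those of $\Phi$. So $Q$ is convex, and it is compact in $C^3$. After enlarging $C_5$ and $C_6$, it contains $-\Delta\bar U$, where $\bar U=\nabla^\perp(-\frac12y\cdot J\M y)$, with $\M(0,\cdot)$ mollified in $\rho$ and the stream function cut off like that of $w_*$.

By Lemma \ref{known}, the solutions issued from $Q$ form a compact family in $C([0,T];H^4)$. Hence there is $h=h(s_1)>0$ such that a solution which is $\frac34$-admissible on $[\sigma,0]$ is admissible on $[\max(\sigma-3h,s_1),0]$. To see this, freeze $U^I$ and $\varphi$ on the added interval. Also, admissibility on a given interval is an open condition on $Q$.

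For $\tilde v\in Q$, let $\sigma_*(\tilde v)\ge s_1$ be the infimum of the $\sigma$ for which its solution is admissible on $[\sigma,0]$. Choose such a $\sigma\le\sigma_*(\tilde v)+h$, and let $\mathcal F(\tilde v)=\tilde v_0^\sharp\in Q$. Take $\tilde v_0$ as in \eqref{fan}, let $U$ be its solution, and put $\sigma=\min(\sigma_*(\tilde v_0)+2h,0)$.

By openness, the responses to all data near $\tilde v_0$ are defined on $[\sigma,0]$. By \eqref{weber}, the linearity of transport and continuous dependence, we conclude the following. \emph{On $[\sigma,0]$, $U$ is a limit of convex combinations of responses $U_j^\sharp$ to solutions $U_j$ which tend to $U$.} We shall deduce that $U$ is $\frac34$-admissible on $[\sigma,0]$. By the choice of $h$, this forces admissibility on $[s_1,0]$.

Take a combination very close to $U$, and put the difference into $U^{II}$. Let $\varphi^\sharp$ be the same combination of the angles $\varphi_j^\sharp$. For $\rho\ge2/\beta$, each input angle $\varphi_j$ is within $\delta$ of the angle of the principal axes of $\sym M$, and $\varphi^\sharp_j-\varphi_j=O(K\delta)$. So \eqref{far} survives the averaging and now holds for $M$ itself. It follows that $\varphi^\sharp$ is also within $\delta$ of the angle of the principal axes, which is \eqref{close}.

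Then \eqref{angle}, \eqref{far} and \eqref{near} give (A3) with the factor $3/4$. Conditions (A0)--(A2) are convex for a fixed angle, and the change of angle by $2\delta$ is negligible in (A1).

\textbf{Step 6.} \emph{The gaps.} Let $y(s),y'(s)$ be trajectories of $U$ which start on $X=0$, on two consecutive tracks. We follow them while $\rho\ge\beta^{-1/2}$. Let $M[U]$ be the mean of $\nabla U$ over the disc of radius $|y(s)|$. Let $b$ solve $\dot b=-M[U]^Tb$ and annihilate the stable direction of this system. Locally the leaves are nearly parallel lines. So, up to $o(1)$ and for any choice of the frames, the gap is $\gap=\log(b\cdot y'/b\cdot y)$. Its derivative is
\[
\mathcal L[U]=\frac{b\cdot(U(y')-M[U]y')}{b\cdot y'}-\frac{b\cdot(U(y)-M[U]y)}{b\cdot y}.
\]
With $y,y',b$ fixed, $\mathcal L$ is linear, and we may evaluate it on each response. The kicks, the top piece and the errors of Step 4 contribute $o(\beta)a$.

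By Lemma \ref{decay}, a piece of layer $n$ contributes at most $C\beta ae^{-c\Delta}e^{-c|\rho-(n-s)|}$. So, up to $o(\beta)$ per unit clock time, only bounded lags and bounded ratios of scales matter. For these the piece is close to its model. After a bounded initial clock time, $y$ and $y'$ are close to points $Ze^u$ and $Z'e^u$, and $b$ is nearly parallel to $e^*$. The terms containing $M[U]$ cancel in this limit. So the time integral of the contribution is
\[
\beta\big(\mathsf D[q](Z')-\mathsf D[q](Z)\big)+o(\beta).
\]
The pieces which act near the ends of the time interval contribute $O(\beta)$ in total.

Now sum \eqref{drift} over the pieces. In a unit clock time the increments of $\Theta$ add up to at most $C_Y\gap$. The total clock time is at most $7/\beta$. Hence
\[
|\gap(s'')-\gap(s')|\le C_Y\int_{s'}^{s''}\beta a\,\gap\,ds+C_Y\eta_1+o(1).
\]
We follow the tracks until $s=0$ or $\rho=\beta^{-1/2}$. There, by the form of $\Phi$ and Lemma \ref{geometry}(iii), the bounds of (A4) hold with $C_Y$ in place of $L$. Choose $\eta_1$ much smaller than $(C_\flat m)^{-j_1}$. Gr\"onwall's inequality, used in both directions, then gives the same bounds at the starting time with a larger $C_Y$. This constant does not depend on $L,\eta,j_1$, so we may fix $L$ as twice its value. Thus (A4) holds with the factor $3/4$, and the proof is complete.
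\end{proof}

We can now state and prove the main result.

\begin{main}
Let $\alpha>0$ and $0<\gamma<1$, and let $D\subset\Omega$ be a disc. There exist $T<\infty$ and a solution
\[
u\in C\big([0,T);\,V\cap H^{2+\gamma}(\Omega)\cap C^{2,\gamma}(\overline\Omega)\big)
\]
of \eqref{ea}--\eqref{bc}, whose initial unfiltered vorticity is supported in $D$, such that
\begin{equation}\label{rate}
\frac{C^{-1}}{T-t}\le\|\nabla u(t)\|_{L^\infty}\le\frac C{T-t},\qquad\|u(t)\|_{H^2}\ge\frac{C^{-1}}{T-t}.
\end{equation}
Every weak solution in $L^\infty(0,T';H^2\cap V)$ with the same initial velocity coincides with $u$. In particular, there is no such solution with $T'\ge T$. The initial velocity can be taken arbitrarily small in $H^{2+\gamma}\cap C^{2,\gamma}$.
\end{main}

\begin{proof}
Choose $\gamma'\in(\gamma,1)$. Apply Proposition \ref{finite} with the exponent $\gamma'$, with $x_*$ the center of $D$, and with $\varrho$ so small that $B(x_*,5\varrho r_*)\subset D$. Let $s_1\to-\infty$ and fix $T'<T$.

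By admissibility, on $[0,T']$ the solutions are eventually uniformly Lipschitz in the disc $|z|\le5r_*$, and $v(t)$ is supported in $|z|\le\frac92r_*$. By \eqref{weber}, $v$ is uniformly bounded. Hence $u$, and therefore its flow, are uniformly bounded in $C^{1,\gamma'}$. Using \eqref{weber} once more, we bound $v$ uniformly in $C^{\gamma'}$.

A subsequence therefore converges, for every $T'<T$, to a solution of \eqref{weber} with $v\in L^\infty(0,T';C^{\gamma'})$ compactly supported in $\Omega$. The Stokes estimates bound $u$ in $C^{2,\gamma'}$, and in $H^{2+\gamma''}$ for all $\gamma''<\gamma'$. Continuity in time follows by interpolation. Uniqueness follows from \eqref{stab}.

Recall that $\nabla_xu=-e^{-\beta s}\nabla_yU$ and $e^{-\beta s}=1/(\beta(T-t))$. Conditions (A0)--(A3) give the upper bound in \eqref{rate} for $|z|\le5r_*$. Outside this disc $\nabla u$ is bounded, by the energy bound and the local regularity for the Stokes system.

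Now consider the means of $\nabla U$ over the discs with $\rho=2/\beta$ and $\rho=3/\beta$. By (A1) and (A3), their norms are close to $|M_0|$ and $e^{-1}|M_0|$. This gives the lower bound for $\|\nabla u\|_{L^\infty}$. The two radii have a fixed ratio, so Poincar\'e's inequality bounds the difference of the two means of $\nabla u$ by $C\|\nabla^2u\|_{L^2}$. This gives the last bound in \eqref{rate}.

Finally, $\lambda u(\lambda t,x)$ is a solution for every $\lambda>0$, which proves the last assertion.
\end{proof}

\section{Discussions and comments}

Together with \cite{YZ}, the Main theorem shows that $s=3$ is the exact threshold for global existence in the spaces $H^s\cap V$, $s\ge2$. In terms of the unfiltered vorticity, $q_0\in L^2$ gives a global solution, while $q_0\in C^{-\epsilon}$ does not, however small $\epsilon>0$ is. The threshold appears in \eqref{gain}: each passage through the horseshoe divides both the amplitude of $v$ and the width of its filaments by about $m$.

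The domain enters only through Lemmas \ref{known} and \ref{remainder} and the Stokes estimates. So the same proof applies in a smooth, bounded, simply connected domain, where Lemma \ref{known} is contained in \cite{Sh2}.

Our initial velocity depends on $\gamma$, and we do not know whether one datum in $\bigcap_{s<3}H^s$ can blow up. The argument gives no information on the stability of the singularity. It also leaves open whether $u$ can be continued beyond $T$ as a weak solution which only has finite energy.

\end{document}
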